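\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathrsfs,lmodern,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Proposition}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{Remark}[thm]{Remark}
\newtheorem{Example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\pD}{{}^{\mathfrak p}\!D}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\setlist[enumerate]{label=(\roman*),font=\normalfont}

\begin{document}

\title{Indeterminacy loci of regular automorphisms of $\CC^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14R10, 37F80; Secondary 14E07, 14M10, 32S60.}
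\keywords{Polynomial automorphism, H\'enon--Sibony map, indeterminacy locus,
complete intersection, perverse sheaf, homology manifold.}

\begin{abstract}
We prove that the two indeterminacy loci of a regular polynomial automorphism
of $\CC^n$ are linear subspaces, in every dimension and every degree. In
particular, every H\'enon--Sibony map is horizontal-like on a product of balls.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

All varieties in this paper are complex, and sheaves and cohomology refer to
the Euclidean topology. We write $\PP^n=\CC^n\sqcup H_\infty$. A polynomial
automorphism $f$ of $\CC^n$ of degree $d\geq2$ extends to a Cremona
transformation of $\PP^n$, and we denote by $I_+$ and $I_-$ the indeterminacy
loci of $f$ and $f^{-1}$, with their reduced structure. They are non-empty
closed subsets of $H_\infty$. The automorphism is called \emph{regular}, or a
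\emph{H\'enon--Sibony map}, if $I_+\cap I_-=\varnothing$.

In the plane these maps are known explicitly. Starting from the theorem of
H. W. E. Jung \cite{Jung42}, S. Friedland and J. Milnor showed that an
automorphism of $\CC^2$ is conjugate either to an elementary map or to a
composition of H\'enon maps $(u,v)\mapsto(P(u)+av,u)$ \cite{FM89}. The latter
are regular, and $I_+$ and $I_-$ are two distinct points. Placing these points
on the coordinate axes is the first step in the study of the dynamics. It
produces the bidisc on which the map behaves like a horseshoe, and it underlies
the description of the escaping set by J. H. Hubbard and R. W. Oberste-Vorth
\cite{HOV94}.

Regular automorphisms in arbitrary dimension were introduced by N. Sibony
\cite{Sibony99}, and their ergodic theory is now highly developed. T.-C. Dinh
and N. Sibony proved the uniqueness of the Green currents and the
equidistribution of saddle points \cite{DS09,DS16}, H. De Th\'elin proved the
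uniqueness of the measure of maximal entropy \cite{DeThelin10}, and G. Vigny has
recently studied the rigidity of the Julia sets \cite{Vigny26}. Much less is
known about the algebraic structure of these maps. The quadratic automorphisms
of $\CC^3$ were listed by J. E. Forn\ae ss and H. Wu \cite{FW98}, but, as
pointed out in \cite{Vigny26}, no classification is available in general.

The first structural question is which varieties can occur as $I_+$ and $I_-$.
By \cite{Sibony99} there is an integer $p$ such that $\dim I_-=p-1$ and
$\dim I_+=n-p-1$, and $f$ maps $H_\infty\setminus I_+$ onto $I_-$. Thus $I_-$
is the image of $\PP^{p-1}$ under a finite morphism. This leaves room for
Veronese varieties and for all their singular projections. The question matters
for the dynamics. The horseshoe picture was abstracted by R. Dujardin
\cite{Dujardin04}, and by T.-C. Dinh and N. Sibony \cite{DS06}, into the notion
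of horizontal-like map, which is stable under transcendental perturbations.
T.-C. Dinh, V.-A. Nguy\^en and N. Sibony proved that this theory applies to a
regular automorphism under the hypothesis that $I_+$ and $I_-$ are linear
\cite[Corollary~1.2 and Section~6]{DNS08}. To our knowledge, this hypothesis
has been verified in the literature only for $n=2$ and for explicit families.

In this paper we show that it always holds. We begin with a topological result.
Given a field $\Lambda$, an irreducible variety $Z$ of dimension $m$ is a
\emph{$\Lambda$-homology manifold} if, for every $z\in Z$, the group
$H^j(Z,Z\setminus\{z\};\Lambda)$ is $\Lambda$ for $j=2m$ and zero otherwise.

\begin{introthm}\label{intro:manifold}
Let $M$ be a smooth irreducible variety of dimension $m+1\geq2$, let
$D\subset M$ be a smooth irreducible divisor, and let $Y\subset\CC^N$ be the
zero set of $N-m-1$ polynomials. Let $\Phi:M\to Y$ be a finite surjective
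morphism which is injective on $M\setminus D$ and satisfies
$\Phi^{-1}(\Phi(D))=D$ as sets. Then $\Phi(D)$ is a $\Lambda$-homology manifold
for every field $\Lambda$.
\end{introthm}

No assumption is made on the degree of $D\to\Phi(D)$. Since the coefficient
field is arbitrary, Theorem~\ref{intro:manifold} excludes even a quadric cone.
Applied to affine cones, it has the following projective consequence.

\begin{introthm}\label{intro:ci}
Let $1\leq p<n$, let $\nu:\PP^p\to\PP^n$ be a morphism, and let $H\subset\PP^n$
be a hyperplane. Assume that the set $\nu^{-1}(H)$ is a hyperplane
$\Pi\subset\PP^p$ and that $\nu$ is injective on $\PP^p\setminus\Pi$. If
$\nu(\PP^p)$ is a set-theoretic complete intersection, then $\nu(\Pi)$ is a
linear subspace of dimension $p-1$.
\end{introthm}

The restriction of a regular automorphism to a general linear space of
dimension $p$ satisfies these hypotheses. This gives the main theorem of the
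paper.

\begin{introthm}\label{intro:main}
Let $f$ be a polynomial automorphism of $\CC^n$ of degree at least two. Then
$\dim I_++\dim I_-\geq n-2$, and if equality holds then $I_+$ and $I_-$ are
linear subspaces. In particular, the indeterminacy loci of a regular
automorphism are complementary linear subspaces of $H_\infty$.
\end{introthm}

The inequality is elementary, and the content of the theorem is the case of
equality. Linearity may fail as soon as the sum of the dimensions is $n-1$, see
Example~\ref{ex:next}. We collect the applications in the next statement.

\begin{introthm}\label{intro:applications}
Let $f$ be a regular automorphism of $\CC^n$ of degree $d$, and set
$p=\dim I_-+1$.
\begin{enumerate}
\item In suitable linear coordinates $(u,v)\in\CC^p\times\CC^{n-p}$ one has
$$
f(u,v)=(P(u,v),0)+\text{terms of degree less than }d,
$$
where $P$ is homogeneous of degree $d$ and vanishes exactly on $\{u=0\}$.
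\item In these coordinates, for $R$ large, $f$ and all holomorphic maps close
enough to it are horizontal-like on $\{|u|<R\}\times\{|v|<R\}$, and their
equilibrium measures are exponentially mixing and hyperbolic.
\item The escaping set $U_+$ of $f$ is homotopy equivalent to the mapping
telescope of a self-map of degree $d^p$ of the sphere $S^{2p-1}$. Its only
non-zero reduced homology group is $H_{2p-1}(U_+,\ZZ)\simeq\ZZ[1/d]$.
\item If both $f$ and $f^{-1}$ are quadratic, then $n=2p$ and $f$ is affinely
conjugate to $(u,v)\mapsto(Q(u)+Av,u)$, where $A\in\GL_p(\CC)$ and $Q$ is a
quadratic polynomial map whose quadratic part vanishes only at the origin.
\end{enumerate}
\end{introthm}

Part (ii) is the result of \cite{DNS08} with the linearity hypothesis removed.
Part (iii) extends to all dimensions the computation
$\pi_1(U_+)\simeq\ZZ[1/d]$ of \cite{HOV94}, and part (iv) extends the quadratic
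case of \cite{FM89}.

The proof of Theorem~\ref{intro:main} compares two descriptions of the image
$f(L)$ of a general linear space $L$ of dimension $p$. Since $L$ avoids $I_+$
at infinity, the closure of $f(L)$ is parametrized by $\PP^p$. Since $I_-$ has
dimension $p-1$, the same variety is cut out by $n-p$ linear combinations of
the components of $f^{-1}$. The parametrization identifies points only along
$I_-$. On a complete intersection the sheaf recording these identifications is
perverse up to a shift, and this forces the constant sheaf of the cone over
$I_-$ to satisfy Poincar\'e duality. Taking coefficients in $\FF_\ell$, we find
that no prime $\ell$ divides the degree of $I_-$.

Some of the topological ingredients are known. The perversity of the constant
sheaf on a complete intersection goes back to L\^e D\~ung Tr\'ang \cite{Le79}.
The sheaf recording the identifications is the multiple-point complex of
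B. Hepler and D. B. Massey, who observed that it is perverse
\cite{HM16,Hepler19}. The relation between homology manifolds and the
intersection complex is due to W. Borho and R. MacPherson \cite{BM83}. The last
step is a homological form of D. Prill's theorem on cones
\cite{Prill67,Cones26}. We include proofs of the versions that we use.

\subsection*{Organization of the paper}
Section~\ref{sec:leading} describes the image of a general linear space under
an automorphism. In Section~\ref{sec:perverse} we prove
Theorem~\ref{intro:manifold}, and in Section~\ref{sec:linearity} we deduce
Theorems~\ref{intro:ci} and \ref{intro:main}. Sections~\ref{sec:dynamics} and
\ref{sec:quadratic} contain the proof of Theorem~\ref{intro:applications}. We
close in Section~\ref{sec:examples} with examples showing the role of the
hypotheses.

\section{Leading forms and general linear spaces}\label{sec:leading}

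Let $f$ be a polynomial automorphism of $\CC^n$ of degree $d\geq2$, and let
$g=f^{-1}$. Then $g$ has degree $e\geq2$. We denote by
$\bar f,\bar g:\CC^n\to\CC^n$ the homogeneous parts of $f$ and $g$ of degrees
$d$ and $e$, and we set
$$
Z_+=\bar f^{-1}(0),\qquad Z_-=\bar g^{-1}(0).
$$
The extension of $f$ to $\PP^n$ is $[t:x]\mapsto[t^d:t^df(x/t)]$. These forms
have no common factor, and their common zeros are given by $t=\bar f(x)=0$.
Hence $Z_+$ is the affine cone over $I_+$, and likewise $Z_-$ is the affine
cone over $I_-$. The following lemma is standard, see \cite{Sibony99}.

\begin{Lemma}\label{lem:dimensions}
One has $\bar f(\CC^n)\subset Z_-$ and $\bar g(\CC^n)\subset Z_+$. Moreover,
$1\leq\dim Z_\pm\leq n-1$ and
$$
\dim Z_++\dim Z_-\geq n,
$$
with equality if $f$ is regular.
\end{Lemma}

\begin{proof}
The homogeneous part of degree $de$ of $g\circ f$ is $\bar g\circ\bar f$. Since
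$g\circ f$ is the identity and $de>1$, we get $\bar g\circ\bar f=0$. In the
same way $\bar f\circ\bar g=0$. This proves the two inclusions.

The set $Z_+$ is a non-empty fiber of the morphism $\bar f:\CC^n\to Z_-$, so
$\dim Z_+\geq n-\dim Z_-$. Since $\bar f$ and $\bar g$ are non-zero, both cones
have dimension at most $n-1$, and hence both have dimension at least one. If
$f$ is regular, then $Z_+\cap Z_-=\{0\}$. All the irreducible components of the
two cones pass through the origin, and therefore $\dim Z_++\dim Z_-\leq n$.
\end{proof}

\begin{Proposition}\label{prop:section}
Assume that $\dim Z_++\dim Z_-=n$, and set $p=\dim Z_-$. Let $L\subset\CC^n$ be
a vector subspace of dimension $p$ with $L\cap Z_+=\{0\}$, and let
$\overline L\simeq\PP^p$ be its closure in $\PP^n$. Then:
\begin{enumerate}
\item $f$ restricts to a morphism $\nu:\overline L\to\PP^n$ which is injective
on $L$, and $\nu^{-1}(H_\infty)=\overline L\cap H_\infty$ as sets;
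\item $\nu(\overline L)$ is the zero set of $n-p$ forms;
\item $\nu(\overline L\cap H_\infty)=I_-$, and so $\bar f(L)=Z_-$.
\end{enumerate}
A general subspace $L$ of dimension $p$ satisfies $L\cap Z_+=\{0\}$.
\end{Proposition}

\begin{proof}
The last assertion holds because $Z_+$ is a cone of dimension $n-p$. Since
$\overline L$ does not meet $I_+$, the restriction $\nu$ is a morphism. Its
first coordinate is $t^d$, and it agrees with $f$ on $L$. This proves (i).

Let $\lambda_1,\ldots,\lambda_{n-p}$ be linear forms defining $L$. Consider the
forms of degree $e$
$$
G_i(y_0,y)=y_0^e\,\lambda_i\bigl(g(y/y_0)\bigr),\qquad i=1,\ldots,n-p,
$$
and let $W\subset\PP^n$ be their common zero set. Then $W\cap\CC^n=f(L)$. A
point $[0:y]$ belongs to $W$ if and only if $\bar g(y)\in L$. By
Lemma~\ref{lem:dimensions} we have $\bar g(y)\in Z_+$, so this happens if and
only if $\bar g(y)=0$. Thus $W\cap H_\infty=I_-$, which has dimension $p-1$.

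Every irreducible component of $W$ has dimension at least $p$. Hence no
component lies in $H_\infty$, and $W$ is the closure of $f(L)$. This closure is
$\nu(\overline L)$, which proves (ii). By (i),
$$
\nu(\overline L\cap H_\infty)=W\cap H_\infty=I_-.
$$
On $\overline L\cap H_\infty$ the map $\nu$ is given by $\bar f$, and passing
to affine cones gives $\bar f(L)=Z_-$.
\end{proof}

\section{Perverse sheaves and homology manifolds}\label{sec:perverse}

Fix a field $\Lambda$ of any characteristic. On a variety we consider the
bounded derived category of algebraically constructible sheaves of
$\Lambda$-vector spaces, with the middle perverse $t$-structure
$(\pD^{\leq0},\pD^{\geq0})$ and the Verdier duality $\DD$. We use the following
standard facts, for which we refer to \cite[Sections~1.4, 2.1, 2.2 and
4.1]{BBD82} and \cite[Chapter~3]{Achar21}.

\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} The category $\pD^{\geq0}$ is stable under extensions and under
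the shift $[-1]$. A distinguished triangle whose three terms are perverse gives
a short exact sequence of perverse sheaves.
\item\label{P2} If $\mathscr F$ is a constructible sheaf whose support has
dimension at most $m$, then $\mathscr F[m]\in\pD^{\leq0}$. If $K$ is a perverse
sheaf whose support has dimension at most $s$, then $\mathscr H^j(K)=0$ for
$j<-s$.
\item\label{P3} The functor $\DD$ is an exact anti-equivalence of the category
of perverse sheaves, and it preserves supports. On a smooth variety of pure
dimension $m$, the complex $\Lambda[m]$ is perverse and self-dual.
\item\label{P4} The direct image by a finite morphism is $t$-exact and commutes
with $\DD$. If $i$ is a closed embedding, then $K\in\pD^{\geq0}$ if and only if
$i_*K\in\pD^{\geq0}$.
\item\label{P5} If $j$ is an affine open embedding, then $j^*$ and $j_!$ are
$t$-exact.
\item\label{P6} Let $Z$ be irreducible of dimension $m$, with smooth locus
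$Z^\circ$. Up to isomorphism, there is exactly one perverse sheaf on $Z$ which
restricts to $\Lambda[m]$ on $Z^\circ$ and has no non-zero subobject or
quotient supported on $Z\setminus Z^\circ$.
\end{enumerate}

\begin{Lemma}\label{lem:equations}
If $Y\subset\CC^N$ is the zero set of $r$ polynomials, then
$\Lambda_Y[N-r]\in\pD^{\geq0}$.
\end{Lemma}

\begin{proof}
We argue by induction on $r$, the case $r=0$ being \ref{P3}. Let $Y'$ be the
zero set of the first $r-1$ polynomials, and set $K=\Lambda_{Y'}[N-r+1]$. By
induction $K\in\pD^{\geq0}$. Let $i:Y\to Y'$ and $j:Y'\setminus Y\to Y'$ be the
inclusions. There is a distinguished triangle
$$
K[-1]\longrightarrow i_*\Lambda_Y[N-r]\longrightarrow j_!j^*K
\xrightarrow{\ +1\ }.
$$
The embedding $j$ is affine, since $Y$ is defined in $Y'$ by one equation. By
\ref{P1} and \ref{P5} the first and third terms belong to $\pD^{\geq0}$. Hence
so does the second, and we conclude by \ref{P4}.
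\end{proof}

\begin{Lemma}\label{lem:small-support}
Let $\pi:D\to Z$ be a finite morphism, where $D$ is smooth of pure dimension
$m$, and let $K$ be a perverse sheaf on $Z$ whose support has dimension less
than $m$. Then
$$
\Hom(\Lambda_Z[m],K)=0,\qquad \Hom(K,\pi_*\Lambda_D[m])=0.
$$
\end{Lemma}

\begin{proof}
By \ref{P2}, the cohomology sheaves of $K$ lie in degrees greater than $-m$.
Hence $\Hom(\mathscr F[m],K)=0$ for every sheaf $\mathscr F$, which gives the
first equality. By \ref{P3} the same vanishing holds with $\DD K$ in place of
$K$. Since $\pi$ is finite, $\pi_*\Lambda_D$ is a sheaf, and
$\pi_*\Lambda_D[m]$ is self-dual by \ref{P3} and \ref{P4}. Therefore
$$
\Hom(K,\pi_*\Lambda_D[m])\simeq\Hom(\pi_*\Lambda_D[m],\DD K)=0,
$$
as required.
\end{proof}

For the rest of the section, $\Phi:M\to Y$ and $D$ are as in
Theorem~\ref{intro:manifold}. We set $Z=\Phi(D)$, and we denote by $\pi:D\to Z$
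the restriction of $\Phi$ and by $i:Z\to Y$ the inclusion. The morphism $\pi$
is finite and surjective, so $Z$ is an irreducible closed subvariety of
dimension $m$. We define a constructible sheaf $\mathscr Q$ on $Z$ by the exact
sequence
\begin{equation}\label{eq:on-Z}
0\longrightarrow\Lambda_Z\longrightarrow\pi_*\Lambda_D
\longrightarrow\mathscr Q\longrightarrow0.
\end{equation}

\begin{Proposition}\label{prop:subobject}
The complexes $\Lambda_Z[m]$ and $\mathscr Q[m]$ are perverse, and
$\Lambda_Z[m]\to\pi_*\Lambda_D[m]$ is a monomorphism of perverse sheaves.
\end{Proposition}

\begin{proof}
The stalk of $\Phi_*\Lambda_M$ at $y\in Y$ is the space of $\Lambda$-valued
functions on the non-empty finite set $\Phi^{-1}(y)$. Hence the natural map
$\Lambda_Y\to\Phi_*\Lambda_M$ is injective, and it is an isomorphism over
$Y\setminus Z$, where each fiber is a single point. Since $\Phi^{-1}(Z)=D$,
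proper base change identifies its restriction to $Z$ with the first map in
\eqref{eq:on-Z}. We obtain an exact sequence of sheaves on $Y$
\begin{equation}\label{eq:on-Y}
0\longrightarrow\Lambda_Y\longrightarrow\Phi_*\Lambda_M
\longrightarrow i_*\mathscr Q\longrightarrow0,
\end{equation}
and so a distinguished triangle
$$
\Phi_*\Lambda_M[m]\longrightarrow i_*\mathscr Q[m]\longrightarrow
\Lambda_Y[m+1]\xrightarrow{\ +1\ }.
$$
The complex $\Phi_*\Lambda_M[m+1]$ is perverse by \ref{P3} and \ref{P4}, so the
first term lies in $\pD^{\geq0}$. The third term lies in $\pD^{\geq0}$ by
Lemma~\ref{lem:equations}, applied with $r=N-m-1$. By \ref{P1} and \ref{P4} we
get $\mathscr Q[m]\in\pD^{\geq0}$. Since $\dim Z=m$, it follows from \ref{P2}
that $\mathscr Q[m]$ is perverse.

Next, \eqref{eq:on-Z} gives a distinguished triangle
$$
\mathscr Q[m-1]\longrightarrow\Lambda_Z[m]\longrightarrow\pi_*\Lambda_D[m]
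\xrightarrow{\ +1\ }.
$$
The first term lies in $\pD^{\geq0}$ and the third is perverse. Hence
$\Lambda_Z[m]\in\pD^{\geq0}$, and it is perverse by \ref{P2}. All three terms
of the triangle $\Lambda_Z[m]\to\pi_*\Lambda_D[m]\to\mathscr Q[m]$ are now
perverse, and the last assertion follows from \ref{P1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:manifold}]
By Proposition~\ref{prop:subobject}, $\Lambda_Z[m]$ is perverse. By the first
equality in Lemma~\ref{lem:small-support}, it has no non-zero quotient
supported on $Z\setminus Z^\circ$. A subobject of $\Lambda_Z[m]$ supported on
$Z\setminus Z^\circ$ is also a subobject of $\pi_*\Lambda_D[m]$, again by
Proposition~\ref{prop:subobject}, so it vanishes by the second equality.

Thus $\Lambda_Z[m]$ has the properties listed in \ref{P6}. By \ref{P3}, so does
its dual $\omega_Z[-m]$, where $\omega_Z$ is the dualizing complex. Hence
$\Lambda_Z\simeq\omega_Z[-2m]$. If $i_z$ is the inclusion of a point $z\in Z$,
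then $i_z^!\omega_Z\simeq\Lambda$, and so
$$
H^j(Z,Z\setminus\{z\};\Lambda)=H^j(i_z^!\Lambda_Z)\simeq H^j(\Lambda[-2m]).
$$
This is $\Lambda$ for $j=2m$ and zero otherwise.
\end{proof}

\section{Linearity}\label{sec:linearity}

We now specialize to affine cones. The next lemma is the form of Prill's
theorem \cite{Prill67} that we need; see also \cite{Cones26}.

\begin{Lemma}\label{lem:cone}
Let $X\subset\PP^{n-1}$ be an irreducible variety of dimension $p-1\geq0$, let
$Z\subset\CC^n$ be the affine cone over $X$, and let $\ell$ be a prime number.
If $Z$ is an $\FF_\ell$-homology manifold, then $\ell$ does not divide
$\deg X$.
\end{Lemma}

\begin{proof}
All cohomology groups have coefficients in $\FF_\ell$. Set
$Z^*=Z\setminus\{0\}$. Since $Z$ is contractible, we have
$H^j(Z^*)\simeq H^{j+1}(Z,Z^*)$ for $j>0$. Hence $H^j(Z^*)=0$ for $0<j<2p-1$.

The projection $Z^*\to X$ is the $\CC^*$-bundle associated with
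$\mathcal O_X(-1)$. If $h\in H^2(X)$ is the hyperplane class, its Gysin
sequence contains
$$
H^{j-2}(X)\xrightarrow{\ \cup h\ }H^j(X)\longrightarrow H^j(Z^*).
$$
The first map is therefore surjective for $j=2,4,\ldots,2p-2$. Since $X$ is
connected, $h^{p-1}$ generates $H^{2p-2}(X)$. Since $X$ is irreducible,
evaluation on the fundamental class is an isomorphism
$H^{2p-2}(X)\to\FF_\ell$. It sends $h^{p-1}$ to the residue of $\deg X$, which
must then be non-zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:ci}]
Choose coordinates $[t:z]$ on $\PP^p$ and $[y_0:y]$ on $\PP^n$, with
$z\in\CC^p$ and $y\in\CC^n$, such that $\Pi=\{t=0\}$ and $H=\{y_0=0\}$. Then
$$
\nu([t:z])=[t^d:\varphi(t,z)]
$$
for some $d\geq1$, where $\varphi=(\varphi_1,\ldots,\varphi_n)$ consists of
forms of degree $d$, and $t,\varphi_1,\ldots,\varphi_n$ vanish simultaneously
only at the origin. In particular $\nu$ is finite. Hence $\nu(\PP^p)$ has
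dimension $p$, and
$$
X=\nu(\Pi)=\nu(\PP^p)\cap H
$$
is irreducible of dimension $p-1$. Let $Z\subset\CC^n$ be the affine cone over
$X$.

Let $G_1,\ldots,G_{n-p}$ be forms whose zero set is $\nu(\PP^p)$. Define
$$
Y=\{(t,y)\in\CC^{n+1}\mid G_1(t^d,y)=\cdots=G_{n-p}(t^d,y)=0\}
$$
and
$$
\Phi:\CC^{p+1}\longrightarrow Y,\qquad \Phi(t,z)=(t,\varphi(t,z)).
$$
The components of $\Phi$ are homogeneous of positive degree and have only the
origin as a common zero. By the graded Nakayama lemma, $\Phi$ is finite.

Let $(t,y)\in Y$ with $t\neq0$. The point $[t^d:y]$ belongs to
$\nu(\PP^p)\setminus H$, so it has exactly one preimage under $\nu$. This
preimage has exactly one representative $(t,z)$ with the given first
coordinate, and the equality $\nu([t:z])=[t^d:y]$ is equivalent to
$\varphi(t,z)=y$. Thus $\Phi$ is bijective over $Y\cap\{t\neq0\}$. On the other
hand, $Y\cap\{t=0\}=\{0\}\times Z$. The inverse image of this set is the
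hyperplane $D=\{t=0\}\subset\CC^{p+1}$, and $\Phi(D)=\{0\}\times Z$ because
$\nu(\Pi)=X$.

The hypotheses of Theorem~\ref{intro:manifold} are therefore satisfied with
$m=p$ and $N=n+1$. Hence $Z$ is an $\FF_\ell$-homology manifold for every prime
$\ell$. By Lemma~\ref{lem:cone} we get $\deg X=1$, so $X$ is linear.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:main}]
Since $\dim I_\pm=\dim Z_\pm-1$, Lemma~\ref{lem:dimensions} gives the
inequality and shows that equality holds if $f$ is regular. Assume that
equality holds. By parts (i) and (ii) of Proposition~\ref{prop:section}, the
restriction of $f$ to a general $\overline L$ satisfies the hypotheses of
Theorem~\ref{intro:ci} with $H=H_\infty$. By part (iii), $I_-$ is linear. The
assumption is symmetric in $f$ and $f^{-1}$, so $I_+$ is linear as well. If $f$
is regular, these two subspaces of $H_\infty\simeq\PP^{n-1}$ are disjoint and
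their dimensions add up to $n-2$. Hence they are complementary.
\end{proof}

\begin{Remark}
For $a\in\GL_n(\CC)$, the indeterminacy loci of $a\circ f$ and of its inverse
are $I_+$ and $a(I_-)$. Hence equality holds in Theorem~\ref{intro:main} if and
only if $a\circ f$ is regular for a general $a$.
\end{Remark}

\section{Normal forms and escaping sets}\label{sec:dynamics}

In this section $f$ is a regular automorphism of degree $d$. By
Theorem~\ref{intro:main} we have $\CC^n=Z_-\oplus Z_+$. We choose linear
coordinates $(u,v)\in\CC^p\times\CC^{n-p}$ such that
\begin{equation}\label{eq:coordinates}
Z_+=\{u=0\},\qquad Z_-=\{v=0\},
\end{equation}
and we denote by $|\cdot|$ the Euclidean norm.

\begin{Proposition}\label{prop:normal-form}
Parts \textup{(i)} and \textup{(ii)} of Theorem~\ref{intro:applications} hold
in the coordinates \eqref{eq:coordinates}.
\end{Proposition}

\begin{proof}
By Lemma~\ref{lem:dimensions}, $\bar f$ takes values in $\{v=0\}$. Hence
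$\bar f=(P,0)$, and the zero set of $P$ is $Z_+=\{u=0\}$. This is (i).

For (ii) we apply \cite[Corollary~1.2]{DNS08}, which states the following. If
the indeterminacy loci of a regular automorphism $f$ are the linear spaces
$I_+=H_\infty\cap\{u=0\}$ and $I_-=H_\infty\cap\{v=0\}$, then for $R$ large
every holomorphic map on $\{|u|<R\}\times\{|v|<R\}$ close enough to $f$ is
horizontal-like, and its equilibrium measure is exponentially mixing and
hyperbolic. The hypothesis is exactly \eqref{eq:coordinates}.
\end{proof}

The escaping set $U_+$ is the set of points whose forward orbit is unbounded.
Filtrations for regular automorphisms, defined by neighborhoods of $I_\pm$, were
constructed in \cite{Sibony99,SW03}. In the coordinates \eqref{eq:coordinates}
one can use the same sets as in the plane. For $R>0$ set
$$
V_+=\{|u|>R,\ |u|>|v|\},\qquad V_-=\{|v|>R,\ |v|\geq|u|\}.
$$

\begin{Lemma}\label{lem:filtration}
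For $R$ large one has $f(V_+)\subset V_+$ and
$U_+=\bigcup_{k\geq0}f^{-k}(V_+)$.
\end{Lemma}

\begin{proof}
On the closed cone $\{|v|\leq|u|\}$ the homogeneous map $P$ vanishes only at
the origin. Hence there is $c>0$ such that $|P(u,v)|\geq3c|u|^d$ on this cone.
For $R$ large, on $V_+$ we have
\begin{equation}\label{eq:error}
|f(u,v)-\bar f(u,v)|\leq c|u|^d,\qquad c|u|^{d-1}\geq1.
\end{equation}
Writing $(u',v')=f(u,v)$, we get $|u'|\geq2c|u|^d\geq2|u|$ and
$|v'|\leq c|u|^d<|u'|$. Thus $f(V_+)\subset V_+$ and $V_+\subset U_+$. The same
argument, applied to $f^{-1}$ on the cone $\{|u|\leq|v|\}$, shows that for $R$
large $f^{-1}$ maps $V_-$ into itself and at least doubles $|v|$ there.

Let $x=(u,v)\in U_+$. If $f^k(x)\in V_-$, then $|v|\geq2^kR$. Hence this
happens for only finitely many $k\geq0$. The complement of $V_+\cup V_-$ is
bounded, while the forward orbit of $x$ is not. So the orbit meets $V_+$.
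\end{proof}

\begin{Proposition}\label{prop:escaping}
The set $U_+$ is homotopy equivalent to the mapping telescope of a self-map of
$S^{2p-1}$ of degree $d^p$. Its only non-zero reduced homology group is
$H_{2p-1}(U_+,\ZZ)\simeq\ZZ[1/d]$, on which $f$ acts as multiplication by
$d^p$.
\end{Proposition}

\begin{proof}
The set $V_+$ is homeomorphic to the product of $S^{2p-1}$ with the convex set
$\{(s,v)\in\mathbb R\times\CC^{n-p}\mid s>R,\ |v|<s\}$. Hence the map
$(u,v)\mapsto u/|u|$ is a homotopy equivalence $V_+\to S^{2p-1}$, with homotopy
inverse $u\mapsto(2Ru,0)$. By \eqref{eq:error}, along the linear homotopy from
$f(2Ru,0)$ to $\bar f(2Ru,0)$ the first component never vanishes. Thus
$f:V_+\to V_+$ corresponds, up to homotopy, to
$$
S^{2p-1}\longrightarrow S^{2p-1},\qquad u\longmapsto\frac{P(u,0)}{|P(u,0)|}.
$$
The degree of this map is the multiplicity of the isolated zero of
$P(\cdot,0)$, which is $d^p$.

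By Lemma~\ref{lem:filtration}, $U_+$ is the increasing union of the open sets
$f^{-k}(V_+)$. Every compact subset of $U_+$ lies in one of them. Therefore the
natural map from the telescope of the inclusions to $U_+$ is a weak homotopy
equivalence, and hence a homotopy equivalence by Whitehead's theorem. The
homeomorphisms $f^k$ and $f^{k+1}$ identify the inclusion
$f^{-k}(V_+)\subset f^{-k-1}(V_+)$ with $f:V_+\to V_+$. This proves the first
assertion.

It follows that the reduced homology is concentrated in degree $2p-1$, where it
is the direct limit of copies of $\ZZ$ under multiplication by $d^p$. This
limit is $\ZZ[1/d]$. The element $1$ is the image of a generator of
$H_{2p-1}(V_+,\ZZ)$, so $f_*$ sends it to $d^p$. An endomorphism of the group
$\ZZ[1/d]$ is determined by the image of $1$, and the last assertion follows.
\end{proof}

This proves part (iii) of Theorem~\ref{intro:applications}. It also shows that
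$p$ and $d$ can be read from the action of $f$ on the homology of $U_+$, so
both are invariant under topological conjugacy.

\section{Quadratic automorphisms with quadratic inverse}\label{sec:quadratic}

When $f$ and $f^{-1}$ are both quadratic, Theorem~\ref{intro:main} produces
enough affine components to determine $f$ completely. The following statement
contains part (iv) of Theorem~\ref{intro:applications}.

\begin{Proposition}\label{prop:quadratic}
Up to affine conjugacy, the regular automorphisms $f$ of $\CC^n$ with
$\deg f=\deg f^{-1}=2$ are exactly the maps
\begin{equation}\label{eq:henon}
\CC^p\times\CC^p\longrightarrow\CC^p\times\CC^p,\qquad
(u,v)\longmapsto(Q(u)+Av,u),
\end{equation}
where $n=2p$, $A\in\GL_p(\CC)$, and $Q$ is a quadratic polynomial map whose
quadratic part $Q_2$ vanishes only at the origin.
\end{Proposition}

\begin{proof}
The inverse of \eqref{eq:henon} is $(u,v)\mapsto(v,A^{-1}(u-Q(v)))$. It is
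quadratic, and $Z_+=\{u=0\}$, $Z_-=\{v=0\}$. Hence \eqref{eq:henon} is regular.

Conversely, let $f$ be regular with $\deg f=\deg f^{-1}=2$. Let $E_\pm$ be the
vector space of affine functions whose linear part vanishes on $Z_\pm$. Since
$Z_\pm$ are linear by Theorem~\ref{intro:main}, we have $\dim E_+=p+1$ and
$\dim E_-=n-p+1$. By Proposition~\ref{prop:section}, applied to $f$ and to
$g=f^{-1}$, the images of $\bar f$ and $\bar g$ are $Z_-$ and $Z_+$. Hence, for
an affine function $\lambda$, the function $\lambda\circ f$ is affine if and
only if $\lambda\in E_-$, and $\lambda\circ g$ is affine if and only if
$\lambda\in E_+$. So composition with $f$ is an isomorphism $E_-\to E_+$, and
$n=2p$.

Let $v_1,\ldots,v_p$ be linear forms defining $Z_-$, and set $u_i=v_i\circ f$.
Then $1,u_1,\ldots,u_p$ is a basis of $E_+$, so the linear parts of the $u_i$
define $Z_+$. Since $Z_+\cap Z_-=\{0\}$, the pair $(u,v)$ is a system of affine
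coordinates. In these coordinates $\bar f$ vanishes exactly on $\{u=0\}$, and
so $f$ has no quadratic term in $v$ alone. Thus
$$
f(u,v)=\bigl(Q(u)+(A+B(u))v,\ u\bigr),
$$
where $A$ is a constant matrix, $B(u)$ is a matrix of linear forms, and the
quadratic part $Q_2$ of $Q$ vanishes only at the origin. The Jacobian
determinant of $f$ is $\pm\det(A+B(u))$. It is a non-zero constant, so $A$ is
invertible and
$$
f^{-1}(u,v)=\bigl(v,\ (A+B(v))^{-1}(u-Q(v))\bigr).
$$
Since $f^{-1}$ is quadratic, the coefficient $(A+B(v))^{-1}$ of $u$ has degree
at most one. It therefore equals its Taylor polynomial
$A^{-1}-A^{-1}B(v)A^{-1}$. The cubic part of the second component of $f^{-1}$
is then $A^{-1}B(v)A^{-1}Q_2(v)$, and it must vanish.

Each row of $B(v)A^{-1}$ is thus a linear syzygy among the components of $Q_2$.
These components form a regular sequence of quadrics, so their syzygies are
generated by the Koszul relations, whose coefficients are quadratic. Hence
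$B=0$, and $f$ has the form \eqref{eq:henon}.
\end{proof}

\section{Examples}\label{sec:examples}

We conclude with three examples on the hypotheses of
Theorems~\ref{intro:ci} and \ref{intro:main}.

\begin{Example}\label{ex:next}
For the automorphism $(x,y,z)\mapsto(x+yz,y,z)$ of $\CC^3$, both $I_+$ and
$I_-$ are the union of the two lines $\{yz=0\}\subset H_\infty$. Here
$\dim I_++\dim I_-=n-1$, and neither locus is linear.
\end{Example}

\begin{Example}
Consider the automorphism
$$
(a,b,x,y,z)\longmapsto(a,\ b,\ x+a^2,\ y+ab,\ z+b^2)
$$
of $\CC^5$. The closure of the plane $\{x=y=z=0\}$ avoids $I_+$, and it is
mapped isomorphically onto a Veronese surface. Its line at infinity is mapped
onto a smooth conic. Hence the complete intersection hypothesis cannot be
dropped from Theorem~\ref{intro:ci}. The cone over this conic is
$\CC^2/\{\pm1\}$, which is a $\Lambda$-homology manifold whenever $\Lambda$ has
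characteristic different from two. This is why rational coefficients would not
suffice in Section~\ref{sec:linearity}.
\end{Example}

\begin{Example}
The closure of the image of the embedding
$$
\CC^3\longrightarrow\CC^4,\qquad(a,b,c)\longmapsto(a,b,c,a^2+b^2+c^2),
$$
is a smooth quadric, which meets $H_\infty$ in a quadric cone. The embedding
does not extend to a morphism on $\PP^3$. Hence in Theorem~\ref{intro:ci} it is
not enough to assume that $\nu$ is defined on the complement of $\Pi$.
\end{Example}

\begin{Remark}
Theorem~\ref{intro:main} describes the indeterminacy loci as sets. It does not
decide whether the map $P$ in Theorem~\ref{intro:applications} is always
independent of $v$, as it is in Proposition~\ref{prop:quadratic}.
\end{Remark}

\end{document}
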